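\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{The lifetime of a solitary wave in the thermal FPU lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a solitary wave launched into a Fermi-Pasta-Ulam chain in thermal equilibrium at low temperature $T$. The dynamics is Hamiltonian and the estimates are uniform in the number of particles. We prove that on the time scale $1/T$ the wave keeps its shape while its energy obeys the friction law $\dot E=-T\Gamma$. The coefficient $\Gamma\ge0$ is an integral of the squared amplitude with which the wave reflects phonons, and it vanishes for the Toda lattice. For small waves $\Gamma\sim V_3^2(V_4-V_3^2)^2E^3/840$, where $V_j=V^{(j)}(0)$, and the law holds until the wave has lost $48\%$ of its energy. For a linearly stable wave of any size it holds until a fixed amount of energy, independent of $T$, has been lost.
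\end{abstract}

\section{Introduction}

A coherent wave in a warm medium collides with the thermal excitations in its path, and one expects these collisions to wear it down. We prove that this happens, and compute how fast, for the Fermi-Pasta-Ulam (FPU) chain
\[
\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=V'(r_n)-V'(r_{n-1}).
\]
With $u=(r,p)$ and $(Sy)_n=y_{n+1}$ these equations read
\begin{equation}\label{FPU}
\dot u=JH'(u),\qquad J=\begin{pmatrix}0&S-1\\1-S^{-1}&0\end{pmatrix},\qquad H(u)=\sum_nh(u_n),\quad h=\tfrac12p^2+V(r).
\end{equation}

The experiment \cite{FPU} was meant to measure the rate at which energy placed in an organized motion passes to the other degrees of freedom. Zabusky and Kruskal \cite{ZK} connected its failure to do so with solitons. The persistence of FPU solitary waves is now a theorem in several regimes. Friesecke and Pego \cite{FP1,FP2,FP34} proved that small waves are stable, and Mizumachi \cite{M1,M2} extended this to the energy space and to trains of waves. Large waves are treated in \cite{MP} for the Toda lattice and in \cite{HM} for singular potentials. Hoffman and Wayne \cite{HW}, whose paper is our starting point, showed that two waves survive a head-on collision and bounded the energy it scatters.

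These results concern zero temperature, where the perturbation has small total energy. At positive temperature the wave meets an unlimited supply of radiation, and the original question about rates returns. For the thermal chain, \cite{MBC,GMMP} bound from below the time needed for certain quantities to change; see the survey \cite{BCM}. We know of no earlier proof that a solitary wave loses its energy to the bath.

Our main result is that, with probability tending to one as $T\to0$, the energy of a small wave follows the equation
\begin{equation}\label{law}
\frac{dE}{dt}=-T\,\Gamma(E),\qquad \Gamma(E)=\frac{V_3^2(V_4-V_3^2)^2}{840}\,E^3\,(1+o(1))\quad\text{as }E\to0 .
\end{equation}
For $V=\frac12r^2+\frac\alpha3r^3+\frac\beta4r^4$ the constant is $\frac6{35}\alpha^2(\beta-\frac23\alpha^2)^2$. The factor $\beta-\frac23\alpha^2$ measures the distance from the Toda lattice, and it also governs numerically observed thermalization times \cite{BCP}. No noise or damping is added to \eqref{FPU}. Only the initial condition is random.

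The idea that reflected thermal excitations damp a soliton comes from physics, for example \cite{FMS}. Lattice solitons in thermal environments are studied formally and numerically in \cite{AMGB,UTV}. For chains with random springs, \cite{HMWW} derives an attenuation formally from the quadratic terms in the modulation equations, and the analogous terms produce \eqref{law}. The rigorous results \cite{dBD,WH} concern the KdV equation with an external noise.

The proof treats three regions of the lattice differently.
\begin{enumerate}
\item \emph{Ahead of the wave} the solution is close to a stationary random process, because the wave is supersonic.
\item \emph{Near the wave} the solution is the linear response to this process. The rate of change of $E$ is quadratic in the response, and we prove a law of large numbers for it.
\item \emph{Behind the wave} the chain is out of equilibrium and holds all the energy the wave has lost. It might refocus into a second wave which overtakes the first.
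\end{enumerate}
Existing stability theory does not reach the third region, since the thermal energy met in time $s/T$ is of order $s$ and need not be small. We control it with a free energy bound. By invariance of the Gibbs measure, the wake can concentrate no more energy than the wave has lost, however much thermal energy it contains. A virial estimate then shows that so little energy cannot catch up.

This argument cannot go beyond the loss of half the energy, and we do not prove that \eqref{law} persists until the wave has disappeared. We leave this open, together with the fluctuations about \eqref{law}.

\section{Main Results}

We assume
\begin{itemize}
\item {\bf H1} \quad $V\in C^\infty(\R)$, \ $V(0)=V'(0)=0$, \ $V''(0)=1$, \ $V(r)\ge C^{-1}\min(r^2,|r|)$, \ $|V''(r)|\le Ce^{C|r|}$.
\end{itemize}
This includes the quartic potential above when $\beta>2\alpha^2/9$, and the Toda potential $e^r-1-r$. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the $\ell^2$ pairing and norm, and set
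\[
\|y\|_{a,\tau}^2=\sum_ne^{2a(n-\tau)}|y_n|^2,\qquad |y|_{a,\tau}^2=\sum_ne^{-2a|n-\tau|}|y_n|^2 .
\]
The first norm defines the space $\ell^2_a$, and $L^2_a=L^2(e^{2ax}dx)$. The inverse $J^{-1}$ is formed by summing from $-\infty$, so it is bounded on $\ell^2_{-a}$ for $a>0$.

A solitary wave is a localized solution $u_c(n-ct)$, $u_c=(r_c,p_c)$, of \eqref{FPU} on $\Z$. Let $E(c)$ be its energy, and let $\kappa(c)>0$ solve $c\kappa=2\sinh(\kappa/2)$. We consider a family of waves, indexed by a compact interval $I\subset(1,\infty)$, with the following properties.
\begin{itemize}
\item {\bf P1} The profile $r_c$ is even and $u_c(x)$ is $C^2$ in $(x,c)$. Its derivatives of order $0,1,2$ are $O(e^{-\kappa|x|})$ for every $\kappa<\kappa(c)$, locally uniformly in $c$.
\item {\bf P2} $E'(c)>0$.
\item {\bf P3} For each $c\in I$ there are $a_0\in(0,\kappa(c))$ and $C,\mu>0$ as follows. If $y\in\ell^2_{a_0}$ solves $\dot y=JH''(u_c(\cdot-ct))y$ and is orthogonal to $J^{-1}\partial_xu_c(\cdot-ct)$ and $J^{-1}\partial_cu_c(\cdot-ct)$, then $\|y(t)\|_{a_0,ct}\le Ce^{-\mu(t-t')}\|y(t')\|_{a_0,ct'}$ for $t\ge t'$.
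\end{itemize}
If $V_3\neq0$, these hold whenever $I$ is close enough to $1$ \cite{FP1,FP2,FP34}; for the second derivatives see \cite{HW,M2}. For the Toda lattice they hold for every $I$ \cite{MP}.

We put the chain on a ring with $N\ge T^{-2}$ sites $-N/2<n\le N/2$. Let $w(0)$ have the Gibbs distribution, proportional to $e^{-H/T}\prod dr_n\,dp_n$. Let $w(t)$ and $u(t)$ be the solutions of \eqref{FPU} with initial values $w(0)$ and
\[
u_n(0)=u_{c_0}(n)+w_n(0),\qquad E_0:=E(c_0).
\]
An event holds \emph{with high probability} if its complement has probability $O(T^m)$ for every $m$, uniformly in $N$. Given $\eta>0$, we say that $C^1$ functions $\tau,c$ \emph{track} $u$ on a time interval if on that interval
\begin{equation}\label{track}
\max_{|n-\tau(t)|\le|\log T|}\big|u_n(t)-u_{c(t)}(n-\tau(t))\big|+|\dot\tau(t)-c(t)|\le T^{1/2-\eta}.
\end{equation}

\begin{thm}\label{thm:main}
Assume {\bf H1}, $V_3\ne0$ and $V_4\neq V_3^2$. There are $E_*>0$ and a positive $C^1$ function $\Gamma$ on $(0,E_*)$, with the asymptotics \eqref{law}, such that the following holds for $0<E_0<E_*$ and $\eta>0$. Let $\bar E$ solve $\bar E'=-\Gamma(\bar E)$ with $\bar E(0)=E_0$, and define $s_1$ by $\bar E(s_1)=0.52E_0$. With high probability there are functions $\tau,c$ which track $u$ on $[0,s_1/T]$ and satisfy
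\[
|E(c(t))-\bar E(Tt)|\le T^{1/8-\eta}.
\]
In particular, let $t_\theta$ be the first time at which the wave has lost a fraction $\theta\in(0,0.48)$ of its energy. As $T\to0$, $Tt_\theta$ converges in probability to
\[
\int_{(1-\theta)E_0}^{E_0}\frac{dE}{\Gamma(E)}=\frac{420\,\big((1-\theta)^{-2}-1\big)}{V_3^2(V_4-V_3^2)^2E_0^2}\,(1+o(1))\qquad(E_0\to0).
\]
\end{thm}

This theorem combines a friction law for waves of any size with a computation of the coefficient. To state the first we need the largest speed at which a given amount of energy can move. Define the energy flux and the speed limit by
\[
j_n(y)=-\tfrac12V'(r_n)(p_n+p_{n+1}),\qquad \sigma(\Delta)=\sup\Big\{\frac{\sum_nj_n(y)}{H(y)}:\ y=(r,p)\in\ell^2,\ 0<H(y)\le\Delta\Big\}.
\]
By the Cauchy-Schwarz inequality, $\limsup_{\Delta\to0}\sigma(\Delta)\le1$.

\begin{thm}\label{thm:law}
Assume {\bf H1} and {\bf P1}--{\bf P3}, and let $\Gamma$ be given by \eqref{golden} below. Let $\bar c:[0,s_1]\to\operatorname{int}I$ solve
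\[
\frac d{ds}E(\bar c)=-\Gamma(\bar c),\qquad\bar c(0)=c_0 .
\]
Suppose that
\begin{equation}\label{speed}
\sigma(\Delta)<\bar c(s_1)\quad\text{for some }\Delta>E_0-E(\bar c(s_1)).
\end{equation}
Then for every $\eta>0$, with high probability, there are functions $\tau,c$ which track $u$ on $[0,s_1/T]$ and satisfy $|c(t)-\bar c(Tt)|\le T^{1/8-\eta}$.
\end{thm}

Condition \eqref{speed} holds as long as the lost energy is below a positive threshold independent of $T$.

To describe $\Gamma$, put
\[
W(x)=V''(r_c(x))-1,\qquad\Omega(\nu)=2\sin(\nu/2),\qquad P_\pm(\nu)=c\nu\mp\Omega(\nu).
\]
Since $c>1$, each $\lambda\in\R$ determines two wave numbers $k_\pm=P_\pm^{-1}(\lambda)$. They belong to the two phonons which have frequency $\lambda$ in the frame of the wave.

\begin{thm}\label{thm:gamma}
Assume {\bf H1} and {\bf P1}--{\bf P3}, and let $a>0$ be small. For $\lambda\notin2\pi c\Z$ the equation linearized about $u_c$ has a solution with $r$-component $e^{i\lambda t}f(n-ct)$, where $f-e^{ik_+x}\in L^2_a$. Define the reflection amplitude $B(\lambda)=\int Wfe^{-ik_-x}dx$ and
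\begin{equation}\label{golden}
\Gamma(c)=\frac{c^2}{16\pi}\int_0^{2\pi c}\frac{(k_+-k_-)^2\,|B(\lambda)|^2}{P_+'(k_+)P_-'(k_-)}\,d\lambda\ \ge0 .
\end{equation}
\begin{enumerate}
\item[(i)] $\Gamma$ is finite and $C^1$ on $I$.
\item[(ii)] For the Toda lattice $\Gamma\equiv0$.
\item[(iii)] If $V_3\ne0$, then $\Gamma(c)/E(c)^3\to V_3^2(V_4-V_3^2)^2/840$ as $c\downarrow1$.
\end{enumerate}
\end{thm}

Thus a Toda soliton of any size loses no energy on this time scale, and Theorem \ref{thm:law} applies to it for every $s_1$.

When $V_3\neq0$, replacing $u$ by $V_3u$ multiplies $E$ and $T$ by $V_3^2$ and turns $(V_3,V_4)$ into $(1,V_4/V_3^2)$. We may therefore take $V_3=1$ when discussing small waves. With $c^2=1+\eps^2/12$ it is known \cite{FP1} that
\begin{equation}\label{kdv}
\eps^{-2}r_c(X/\eps)\to\varphi(X)=\tfrac14\operatorname{sech}^2(X/2),\qquad E(c)=\tfrac16\eps^3(1+o(1)).
\end{equation}

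\begin{lemma}\label{lem:sigma}
If $V_3=1$, then $\sigma(\Delta)^2\le1+\frac1{12}(6\varkappa\Delta)^{2/3}(1+o(1))$ as $\Delta\to0$, where $\varkappa=12/\sqrt{125}<1.074$.
\end{lemma}

\begin{proof}
Let $H(y)\le\Delta$ and $\sum j_n=\sigma H(y)$ with $\sigma\ge1$. Put $m=\|r\|^2$ and $d=\|(S-1)r\|^2$. From $H(y)\le\|p\|\,\|V'(r)\|$ we get $\|p\|^2=(1+o(1))m$, hence $m\le(1+o(1))\Delta$. Young's inequality gives
\[
2\sigma^2\sum V(r_n)\le\|\tfrac12(1+S^{-1})V'(r)\|^2=\|V'(r)\|^2-\tfrac14\|(S-1)V'(r)\|^2 .
\]
Since $V'^2-2V=\frac23r^3+O(r^4)$, it follows that
\[
(\sigma^2-1)(1+o(1))\,m\le(\tfrac23+o(1))\sum|r_n|^3-(\tfrac14+o(1))\,d .
\]
In particular $d=o(m)$. Let $\tilde r$ be the piecewise linear interpolant of $r$. Then $\int\tilde r^2\le m$ and $\int\tilde r'^2=d$. Since $\max r_n^2\le(md)^{1/2}$, we also have $\sum|r_n|^3\le\int|\tilde r|^3+C(md)^{3/4}$. The sharp inequality of Sz.-Nagy \cite{N}, for which $\varphi$ is an optimizer, gives $\int|\tilde r|^3\le6^{1/2}5^{-3/4}m^{5/4}d^{1/4}$. Maximizing over $d$ we obtain $\sigma^2-1\le(\frac1{10}(\frac23)^{1/3}+o(1))(6m)^{2/3}$, which is the claim.
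\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Regard $\Gamma$ as a function of $E$. By Theorem \ref{thm:gamma} it is positive for small $E$ and satisfies \eqref{law}. By \eqref{kdv}, $c^2-1=\frac1{12}(6E(c))^{2/3}(1+o(1))$. Since $0.481\varkappa<0.52$, Lemma \ref{lem:sigma} gives \eqref{speed} with $\Delta=0.481E_0$ when $E_0$ is small. Now apply Theorem \ref{thm:law}. The statement about $t_\theta$ follows because $\bar E$ is strictly decreasing.
\end{proof}

It remains to prove Theorems \ref{thm:law} and \ref{thm:gamma}. We use the weighted spaces and modulation theory of \cite{PW,FP2}. As in \cite{M1,HW}, we split the perturbation into an exact solution, here the bath $w$, and a part $v$ which decays ahead of the wave, and we impose the orthogonality conditions of those papers. Weighted energy estimates of the kind in Lemma \ref{lem:virial} go back to \cite{MM,M1}, where they rest on smallness of the total energy of the perturbation. Here the free energy bound replaces that smallness.

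Section 3 treats the linear problem. Section 4 contains all the probabilistic estimates and sets up coordinates. Section 5 is deterministic. Theorem \ref{thm:gamma}(iii) is proved in the Appendix.

\section{The Linearized Flow and the Friction Coefficient}

\subsection{Neutral Modes and Decay}

Let $U=u_c(\cdot-\tau)$, so that $c\,\partial_\tau U=JH'(U)$. Put $A=H''(U)=1+W$, where $W$ multiplies the $r$-component by $W(n-\tau)$ and annihilates the $p$-component. Define
\[
\xi_1=\partial_\tau U,\qquad\xi_2=\partial_cU,\qquad\psi_1=H'(U)=cJ^{-1}\xi_1,\qquad\psi_2=J^{-1}\xi_2 .
\]
Differentiating the profile equation and using $J^*=-J$ gives
\begin{equation}\label{modes}
\begin{gathered}
c\partial_\tau\xi_1=JA\xi_1,\quad c\partial_\tau\xi_2=JA\xi_2-\xi_1,\quad c\partial_\tau\psi_1=AJ\psi_1,\quad c\partial_\tau\psi_2=AJ\psi_2-\psi_1/c,\\
\la\psi_1,\xi_1\ra=0,\qquad\la\psi_1,\xi_2\ra=E',\qquad\la\psi_2,\xi_1\ra=-E'/c .
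\end{gathered}
\end{equation}
Let $Q$ be the projection of $\ell^2_a$ onto $\{\psi_1,\psi_2\}^\perp$ along $\operatorname{span}(\xi_1,\xi_2)$. Let $\zeta$ be the vector in this span with $\la\psi_1,\zeta\ra=1$ and $\la\psi_2,\zeta\ra=0$.

In this section $c$ is constant and $\tau=\tau_0+ct$. We denote by $\Phi(t,t')$ the propagator of $\dot y=JAy$. By \eqref{modes} it commutes with $Q$. We omit the center $\tau(t)$ from the norms when it is clear.

The free group $e^{tJ}$ is unitary on $\ell^2$. Its symbol on the line $\operatorname{Im}\nu=a$, and an elementary energy estimate, give respectively
\begin{equation}\label{free}
\|e^{tJ}y\|_{a,\tau+ct}\le Ce^{-(ca-2\sinh(a/2))t}\|y\|_{a,\tau}\quad(t\ge0),\qquad|e^{tJ}y|_{b,\tau+ct}\le e^{Cb|t|}|y|_{b,\tau}\quad(t\in\R),
\end{equation}
for $0<a,b\le1$. The first bound decays if $a<\kappa(c)$.

\begin{lemma}\label{lem:decay}
For every small $a>0$ there are $C,\mu>0$ such that, for all $c\in I$ and $t\ge t'$,
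\[
\|\Phi(t,t')Qy\|_{a,\tau(t)}\le Ce^{-\mu(t-t')}\|y\|_{a,\tau(t')}.
\]
If $\tau$ is used as the time variable, then $\Phi Q$ is $C^1$ in $c$ and its derivative obeys the same bound.
\end{lemma}

\begin{proof}
In the variable $\tau$ the equation has period one up to a shift. The period map $S\Phi Q$ is a bounded operator on the weighted space and is $C^1$ in $c$. If one of its powers has norm at most $\frac14$ at some speed, then that power has norm at most $\frac12$ at nearby speeds. By compactness, {\bf P3} therefore holds with finitely many weights $a_0$ and with uniform constants. Let $a$ be smaller than all of these weights.

Let $y=Qy\in\ell^2_a$ be a solution. Write $y=y^0+y^1$, where $y^0$ is the free solution with the same value at time $t'$. Then $\|y^0\|_a$ decays exponentially. Also $\dot y^1=JAy^1+JWy^0$ with $\|JWy^0\|_{a_0}\le C\|y^0\|_a$. Hence $\|Qy^1\|_{a_0}$ decays exponentially, and so does the norm of $(1-Q)y^1=-(1-Q)y^0$. It follows that $\|JWy\|_a$ decays exponentially. Duhamel's formula for $\dot y=Jy+JWy$ now gives the estimate. For the last claim, differentiate the powers of the period map and decrease $\mu$.
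\end{proof}

From now on we fix $\kappa<\kappa(\min I)$ and a weight $a\le\kappa/4$ as in the lemma.

\subsection{The Response to a Free Wave}

Given a free wave $w(t)=e^{tJ}y$ with $y$ bounded, define its response by
\begin{equation}\label{resp}
v(t)=-\la\psi_1,w(t)\ra\zeta+\int_{-\infty}^t\Phi(t,t')QJWw(t')\,dt',\qquad z=w+v .
\end{equation}
The integral converges in $\ell^2_a$, by Lemma \ref{lem:decay} and \eqref{free} with $b$ small. We have $\la\psi_1,z\ra=\la\psi_2,v\ra=0$, and $\dot z-JAz$ lies in the span of $\xi_1,\xi_2$. Differentiating the two constraints with the help of \eqref{modes} shows that
\begin{equation}\label{gam}
\dot z=JAz-\gamma(w)\xi_1,\qquad\gamma(w):=\big(c\la W\xi_2,w\ra-\la\psi_1,w\ra\big)/E' .
\end{equation}
We will see in Section 4 that the energy of the wave changes at the rate
\begin{equation}\label{qdef}
q=\gamma(w)\la A\xi_1,z\ra-\tfrac12\la\dot Wz,z\ra,\qquad\dot W:=c\,\partial_\tau W .
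\end{equation}
When $z$ is given by \eqref{resp}, this is a quadratic form $q(t;y)$ in $y$.

\begin{lemma}\label{lem:q}
For small $b>0$ we have $|q(t;y)|\le C|w(t)|_{b,\tau(t)}^2$. The trace of $q(t;\cdot)$ has period $1/c$ in $t$, and
\[
\Gamma_0(c):=-c\int_0^{1/c}\tr q(t;\cdot)\,dt
\]
is $C^1$ on $I$ and independent of $\tau_0$. For $L\ge1$, the form $\mathcal Q=\int_0^Lq(t;\cdot)\,dt$ on $\ell^2$ satisfies
\[
\tr\mathcal Q=-\Gamma_0L+O(1),\qquad\|\mathcal Q\|_{\rm tr}\le CL,\qquad\|\mathcal Q\|_{\rm HS}\le CL^{1/2}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:decay} and the decay of $W,\xi_i,\psi_1$,
\begin{equation}\label{qb}
|q(t;y)|\le C|w(t)|_a^2+C\int_{-\infty}^te^{-\mu(t-t')}|w(t')|_a^2\,dt' .
\end{equation}
With \eqref{free} this gives the first bound. Thus $q$, regarded as a form in $w(t)$, has an absolutely summable matrix. This matrix depends only on $(\tau,c)$ and is covariant under integer shifts. Since $e^{tJ}$ is unitary, the trace is periodic. Write the integral in \eqref{resp} in the variable $\tau$ and differentiate in $c$. The free group contributes a factor linear in $t-t'$, and Lemma \ref{lem:decay} controls the rest. So the derivative of the matrix obeys the same bound, and $\Gamma_0$ is $C^1$.

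Let $K(t)=e^{-a|\cdot-\tau(t)|}e^{tJ}$. Then $\|K(t)\|_{\rm HS}\le C$. By the first bound in \eqref{free}, $\|K(t)K(t')^*\|$ decays exponentially in $|t-t'|$. The $TT^*$ argument gives $\int_\R\|K(t)y\|^2dt\le C\|y\|^2$. By \eqref{qb}, $\pm\mathcal Q$ is therefore dominated by a positive form of norm at most $C$ and trace at most $CL$. The bounds on $\mathcal Q$ follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gamma}(i) and (ii)}

We show that $\Gamma_0$ is given by \eqref{golden}. Take $\tau_0=0$ and extend $q$ to complex $y$ as a Hermitian form. The plane waves
\[
w_n(t)=2^{-1/2}(1,-e^{-ik/2})\,e^{i(kn-\Omega(k)t)},\qquad0\le k<4\pi,
\]
resolve the identity with respect to $dk/2\pi$. Hence
\begin{equation}\label{planes}
\Gamma_0=-\frac1{2\pi}\int_0^{4\pi}\bar q(k)\,dk,
\end{equation}
where $\bar q(k)$ is the mean of $q$ over a period for the plane wave $k$. This function is bounded.

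Fix $k=k_+$ with $\lambda=P_+(k)\notin2\pi c\Z$. Under $(n,t)\mapsto(n+1,t+1/c)$, both $z$ and $\gamma$ are multiplied by $e^{i\lambda/c}\ne1$. So $\gamma$ has a primitive $\Theta$ with the same property. Then $\hat z=z+\Theta\xi_1$ solves $\partial_t\hat z=JA\hat z$. Its $r$-component has the form $2^{-1/2}e^{i\lambda t}f(n-ct)$ with $f-e^{ik_+x}\in L^2_a$. This is the solution in the statement.

For real solutions, \eqref{gam} and \eqref{modes} give
\[
q+\tfrac12\la\dot W\hat z,\hat z\ra=\frac d{dt}\Big(\Theta\la A\xi_1,z\ra+\tfrac12\Theta^2\la A\xi_1,\xi_1\ra\Big).
\]
Add this identity for the real and imaginary parts. The expression in parentheses becomes periodic, and so
\begin{equation}\label{qbar}
\bar q=\frac c4\int W'|f|^2dx=-\frac c2\operatorname{Re}\int\bar gf'\,dx,\qquad g:=Wf .
\end{equation}

Let $\Delta_1f=f(\cdot+1)-2f+f(\cdot-1)$ and $D=-i\partial_x$. The function $f$ solves
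\begin{equation}\label{pencil}
\mathcal L_\lambda f:=(i\lambda-c\partial_x)^2f-\Delta_1((1+W)f)=0 .
\end{equation}
Equivalently,
\begin{equation}\label{LS}
f=e^{ik_+x}+m_\lambda(D)g,\qquad m_\lambda=\frac\Omega2\Big(\frac1{P_+-\lambda}-\frac1{P_--\lambda}\Big),
\end{equation}
where the multiplier acts on the line $\operatorname{Im}\nu=a$ and $\hat g(\nu)=\int ge^{-i\nu x}dx$. Since $\operatorname{Im}P_\pm(\nu)\ne0$ for $0<|\operatorname{Im}\nu|<\kappa(c)$, the only possible poles in $|\operatorname{Im}\nu|<\kappa(c)$ are $k_\pm$. Their residues are
\[
\varrho_\pm=\frac{\omega_\pm}{2P_\pm'(k_\pm)},\qquad\omega_\pm=\pm\Omega(k_\pm)=ck_\pm-\lambda .
\]
Use Plancherel's formula and lower the contour to the real axis, on which $m_\lambda$ is real. The half residues give
\begin{align*}
\operatorname{Im}\int\bar gf&=-\operatorname{Im}\hat g(k_+)-\tfrac12\sum_\pm\varrho_\pm|\hat g(k_\pm)|^2,\\
\operatorname{Re}\int\bar gf'&=k_+\operatorname{Im}\hat g(k_+)+\tfrac12\sum_\pm k_\pm\varrho_\pm|\hat g(k_\pm)|^2 .
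\end{align*}
The first quantity vanishes because $W$ is real. Since $\hat g(k_-)=B$, we obtain from \eqref{qbar} and \eqref{planes}
\begin{equation}\label{half}
\Gamma_0=\frac1{16\pi}\int_0^{4\pi c}\frac{(\omega_--\omega_+)\,\omega_-\,|B|^2}{P_+'(k_+)P_-'(k_-)}\,d\lambda .
\end{equation}

We have $k_\pm(\lambda+2\pi c)=k_\mp(\lambda)+2\pi$, so the shift $\lambda\mapsto\lambda+2\pi c$ exchanges the two signs in \eqref{half}. We claim that it preserves $B$. Let $f_+$ be any solution of \eqref{LS}, and let $f_-$ be $e^{-2\pi ix}$ times a solution at $\lambda+2\pi c$. Then $f_-=e^{ik_-x}+m_\lambda(D)Wf_-$. Fourier multipliers and the even function $W$ are symmetric for the pairing $[f_1,f_2]=\int f_1(-x)f_2(x)\,dx$. Therefore
\[
B(\lambda)=[e^{ik_-x},Wf_+]=[f_-,Wf_+]-[m_\lambda(D)Wf_-,Wf_+]=[e^{ik_+x},Wf_-]=B(\lambda+2\pi c).
\]
This also shows that $B$ does not depend on the choice of $f_+$. Adding the two halves of \eqref{half} and using $\omega_+-\omega_-=c(k_+-k_-)$ gives \eqref{golden}, with a bounded integrand. Thus $\Gamma=\Gamma_0$, and (i) follows from Lemma \ref{lem:q}.

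For (ii), take the Toda two-soliton formula \cite{T} with an imaginary second wave number, and differentiate it in the coefficient of the second exponential. This gives a solution of \eqref{pencil} of the form
\[
f=-\Omega(k_+)^{-2}\,\Delta_1\Big(e^{ik_+x}\,\frac{1+A_0e^{-\kappa(c)x}}{1+e^{-\kappa(c)x}}\Big)
\]
with a constant $A_0$. It is asymptotic to $e^{ik_+x}$ at $+\infty$ and to $A_0e^{ik_+x}$ at $-\infty$. On the other hand, moving the contour in \eqref{LS} below the real axis shows that the coefficient of $e^{ik_-x}$ at $-\infty$ is $-i\varrho_-B$. As $\varrho_-\ne0$ and $k_-\ne k_+$, we get $B=0$. \qed

\section{Coordinates for the FPU Flow Near a Wave in a Heat Bath}

Fix a small $\eta>0$ and set
\[
t_1=s_1/T,\qquad\delta=T^{1/2-\eta},\qquad\rho=T^{1/2-2\eta},\qquad L=T^{-1/4},\qquad M=\lfloor T^{-2}/5\rfloor .
\]
Let $\chi$ be the indicator function of $|n|\le M$. Constants never depend on $T$ or $N$, and $T$ is always assumed small.

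\subsection{Estimates in Thermal Equilibrium}

\begin{prop}\label{prop:good}
Fix $\theta\in(0,1)$ and an integer $\ell$. With high probability the following hold.
\begin{enumerate}
\item[(a)] $|w_n(t)|\le\delta$ for $|n|\le2M$ and $0\le t\le t_1$.
\item[(b)] $\sum_{n\in Z}h(u_n(t))\le E_0+\theta$ for $0\le t\le t_1$, whenever $Z\subset[-2M,2M]$ is a union of two intervals of at most $\ell$ sites.
\item[(c)] Let $t_0\in L\Z\cap[0,t_1]$, $c\in T\Z\cap I$ and $\tau_0\in T\Z\cap[-M/2,M/2]$. Let $\mathcal Q$ be the form in Lemma \ref{lem:q} for the path $\tau_0+ct$, and let $X=\chi\,(w(t_0)-\E w)$. Then
\[
|\mathcal Q(X)+T\Gamma(c)L|\le\delta^2L^{1/2}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
The flow preserves the Gibbs measure, under which all $r_n$ and $p_n$ are independent. By {\bf H1} and Laplace's method, their means are $O(T)$ and their variances are $T+O(T^2)$. The $L^m$ norms of $p_n$ and $|r_n|e^{C|r_n|}$ are $O(T^{1/2})$. By invariance, any smooth $F\ge0$ satisfies
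\begin{equation}\label{sup}
\E\sup_{t\le t_1}F(w(t))\le\E F+t_1\E|\dot F| .
\end{equation}
Taking $F=|w_n|^{2m}$ and summing over $n$ shows that (a) fails with probability $O(T^{2\eta m-3})$.

For (b), let $\mathcal B$ be the set of initial data whose solution violates it. Choose $\theta'>0$ with $(1-\theta')(E_0+\theta)\ge E_0+\theta/2$, and let $F=\exp((1-\theta')T^{-1}\sum_Zh(w_n))$. Then $\E F\le C$, and H\"older's inequality gives $\E|\dot F|\le C/T$. There are $O(M^2)$ sets $Z$. So \eqref{sup} gives
\[
\mathbb P(w(0)\in\mathcal B)\le CT^{-6}e^{-(E_0+\theta/2)/T}.
\]
Let $U_0=u(0)-w(0)$, which has $H(U_0)\le E_0$. By {\bf H1},
\[
|H(w+U_0)-H(w)-H(U_0)|\le C\sum_n|U_{0,n}|\,|w_n|\,e^{C|w_n|},
\]
and the right side is $O(T^{1/2})$ in every $L^m$. Hence the event $\mathcal G=\{H(u(0))\le H(w(0))+E_0+\theta/4\}$ holds with high probability. The change of variables $w\mapsto w+U_0$ in the Gibbs integral yields
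\[
\mathbb P(\{u(0)\in\mathcal B\}\cap\mathcal G)\le e^{(E_0+\theta/4)/T}\,\mathbb P(w(0)\in\mathcal B)\le CT^{-6}e^{-\theta/(4T)} .
\]

For (c), the entries of $X$ are independent and centered. Lemma \ref{lem:q} and \eqref{free} show that the sites $|n|>M$ contribute an exponentially small amount to $\tr\mathcal Q$. Therefore $\E\mathcal Q(X)=-T\Gamma L+O(T+T^2L)$. Whittle's inequality \cite{Wh} bounds the $L^m$ norm of a centered quadratic form in independent centered variables by $C_m\|\mathcal Q\|_{\rm HS}\max_i\|X_i\|_{L^{2m}}^2$. Here this is $O(TL^{1/2})$. Since $\delta^2=T^{1-2\eta}$ and there are only polynomially many triples $(t_0,c,\tau_0)$, Markov's inequality proves (c).
\end{proof}

Part (b) is the free energy bound. It does not involve the thermal energy of the chain. Part (c) is uniform in $(\tau_0,c)$, so it can be applied at the random position and speed of the wave. The rest of the proof takes place on the event of Proposition \ref{prop:good}, with $\theta$ and $\ell$ to be chosen in Lemma \ref{lem:virial}.

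\subsection{Tubular Coordinates and the Modulation Equations}

We first pass from the ring to $\Z$. By (b), $|u_n|\le C$ for $|n|\le2M$, with $C$ independent of $\theta$ and $\ell$. So $d=u-w$ satisfies $|\dot d_n|\le C\sum_{|i-n|\le1}|d_i|$ for $|n|<2M$, and $|d_n(0)|\le Ce^{-\kappa|n|}$. By comparison,
\[
|d_n(t)|\le Ce^{Ct}\big(e^{-\kappa n}+e^{\kappa(n-2M)}\big),\qquad0\le n\le2M .
\]
Now replace $u$ and $w$ by $\chi u$ and $\chi w$, extended by zero to $\Z$. They solve \eqref{FPU} up to bounded forcing terms $R_u,R_w$ supported on $|n|\in\{M,M+1\}$. We will only use centers $|\tau|\le C/T$. For these, $|R_u|_{b,\tau}$ and $|R_w|_{b,\tau}$ are $O(e^{-1/T})$ for any $b\ge1/L$. By the last display and $\kappa>a$, so is $\|R_u-R_w\|_{a,\tau}$. These terms are smaller than all the errors below, and we omit them from the formulas.

We seek a decomposition
\begin{equation}\label{ansatz}
u=U+z,\qquad z=w+v,\qquad\la\psi_1,z\ra=\la\psi_2,v\ra=0,
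\end{equation}
where $U,\psi_i$ are evaluated at $(\tau(t),c(t))$. The Jacobian of the two constraints with respect to $(\tau,c)$ is $-(\la\psi_i,\xi_j\ra)+O(\delta+\|v\|_a)$. By \eqref{modes} and {\bf P2} it is uniformly invertible when $\|v\|_a$ is small. The implicit function theorem gives a decomposition at $t=0$ with
\[
|\tau(0)|+|c(0)-c_0|+\|v(0)\|_a\le C\delta,
\]
and continues it in a $C^1$ manner while $\|v\|_a$ is small and $c\in\operatorname{int}I$. Take $\theta$ smaller than the distance from the range of $\bar c$ to $\partial I$. Let $[0,t_*]\subset[0,t_1]$ be the maximal interval on which
\begin{equation}\label{boot}
\|v(t)\|_{a,\tau(t)}\le\rho,\qquad|c(t)-\bar c(Tt)|\le\theta .
\end{equation}

Put $\mathcal N(z)=H'(U+z)-H'(U)-Az$ and $\mathcal N_0(w)=H'(w)-w$. Then
\begin{align}
\dot z&=JAz+J\mathcal N(z)-(\dot\tau-c)\xi_1-\dot c\,\xi_2,\label{zeq}\\
\dot v&=JAv+JG-(\dot\tau-c)\xi_1-\dot c\,\xi_2,\qquad G=Ww+\mathcal N(z)-\mathcal N_0(w).\label{veq}
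\end{align}

\begin{lemma}\label{lem:mod}
On $[0,t_*]$ we have
\[
\dot\tau-c=\gamma(w)+O(\rho^2)=O(\rho),\qquad\frac d{dt}E(c)=q+O(\rho^3)=O(\rho^2),
\]
where $q$ is the expression \eqref{qdef} evaluated on the present $w,z,\tau,c$.
\end{lemma}

\begin{proof}
Differentiate the constraints in \eqref{ansatz} and use \eqref{modes}:
\begin{align*}
\dot c\,\big(E'-\la\partial_c\psi_1,z\ra\big)&=(\dot\tau-c)\la A\xi_1,z\ra-c\la\xi_1,\mathcal N(z)\ra,\\
(\dot\tau-c)\big(E'/c+\la\partial_\tau\psi_2,v\ra\big)+\dot c\,\big(\la\partial_c\psi_2,v\ra-\la\psi_2,\xi_2\ra\big)&=\la\xi_2,G\ra-\la\psi_1,w\ra/c .
\end{align*}
We have $|z_n|\le C$ and $|z_n|\le2\rho e^{a|n-\tau|}$, while $\xi_i$ decays at the rate $\kappa\ge4a$. Hence $c\la\xi_1,\mathcal N(z)\ra=\frac12\la\dot Wz,z\ra+O(\rho^3)$ and $\la\xi_2,G\ra=\la W\xi_2,w\ra+O(\rho^2)$. The derivatives of $\psi_2$ lie in $\ell^2_{-a}$, so their pairings with $v$ are $O(\rho)$. Solving the two equations gives the lemma.
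\end{proof}

\section{Stability and the Proof of Theorem \ref{thm:law}}

The bound \eqref{boot} allows $v$ to grow like $e^{a|n-\tau|}$ behind the wave, which is too weak to control the nonlinearity. We begin by improving it. This is the only place where \eqref{speed} is used.

\begin{lemma}\label{lem:virial}
If $\theta$ is small, $\ell$ is large, and then $b>0$ is small, we have $|z(t)|_{b,\tau(t)}\le C\rho$ on $[0,t_*]$.
\end{lemma}

\begin{proof}
We first bound the energy of $z$ on any interval $Z$ of $\ell$ sites. Let $Z_0$ be the interval of $\ell$ sites centered at $\tau$. On $Z_0$ we have $|z|\le C_\ell\rho$, so
\[
\sum_{Z_0}h(u_n)\ge E(c)-Ce^{-\kappa\ell/2}-C_\ell\rho .
\]
Apply Proposition \ref{prop:good}(b) to $Z\cup Z_0$, and use that $U$ is exponentially small outside $Z_0$. This gives
\[
\sum_Zh(z_n)\le E_0-E(c)+\theta+Ce^{-\kappa\ell/2}+C_\ell\rho\le\Delta .
\]
The last step holds for small $\theta$ and large $\ell$ by \eqref{speed}, because $\bar c$ is nonincreasing and so $c\ge\bar c(s_1)-\theta$.

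Write $z=(r,p)$, $h_n=h(z_n)$ and $j_n=j_n(z)$. As $z$ is bounded, $h_n$ is comparable to $|z_n|^2$ and $|j_n|\le C(h_n+h_{n+1})$. Apply the definition of $\sigma$ to the restriction of $z$ to $Z=(m-\ell,m]$:
\[
\sum_Zj_n\le\sigma(\Delta)\sum_Zh_n+C(h_m+h_{m+1}).
\]
Let $\vartheta_n=e^{-2b|n-\tau|}$ with $b\ell\le1$, and define
\[
e_n=\tfrac12\big(p_n^2+V(r_n)+V(r_{n-1})\big),\qquad\mathcal E=\sum\vartheta_ne_n .
\]
Multiply the previous inequality by $\vartheta_m/\ell$ and sum over $m$. Since $\vartheta_n=\vartheta_m(1+O(b\ell))$ on $Z$,
\begin{equation}\label{flux}
\sum\vartheta_nj_n\le\big(\sigma(\Delta)+C_1/\ell+C_1b\ell\big)\,\mathcal E,
\end{equation}
with $C_1$ independent of $b$ and $\ell$.

Now write \eqref{zeq} as $\dot z=JH'(z)+F$, where
\[
F=J\big(H'(U+z)-H'(U)-H'(z)\big)-(\dot\tau-c)\xi_1-\dot c\,\xi_2 .
\]
The expression on which $J$ acts is $O(|U||z|)$, so $\|F\|\le C\rho$ by \eqref{boot} and Lemma \ref{lem:mod}. For $F=0$ one has $\dot e_n=j_{n-1}-j_n$. Hence
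\[
\dot{\mathcal E}\le\sum_n\big(\dot\vartheta_ne_n+(\vartheta_{n+1}-\vartheta_n)j_n\big)+C\rho\,\mathcal E^{1/2}.
\]
For $n<\tau-1$ we have $\dot\vartheta_n=-2b\dot\tau\vartheta_n$ and $\vartheta_{n+1}-\vartheta_n=(e^{2b}-1)\vartheta_n$. We may use these formulas at all sites at a cost $O(\rho^2)$, because $|z_n|\le C\rho$ for $n\ge\tau-2$. By \eqref{flux}, after enlarging $C_1$,
\[
\dot{\mathcal E}\le-2b\big(\dot\tau-\sigma(\Delta)-C_1/\ell-C_1b\ell\big)\mathcal E+C\rho^2+C\rho\,\mathcal E^{1/2}.
\]
Here $\dot\tau\ge\bar c(s_1)-\theta-C\rho$. By \eqref{speed}, the bracket is bounded below by a positive constant when $\theta$, $1/\ell$ and $b\ell$ are small. Since $\mathcal E(0)\le C\delta^2$, we conclude that $\mathcal E\le C\rho^2$.
\end{proof}

Fix such $\theta,\ell,b$ with $b\le\min(a/4,\eta)$. Then $|v_n|\le C\rho e^{b|n-\tau|}$ behind the wave and $|v_n|\le\rho$ ahead of it. By Taylor's theorem, $|G-Ww|\le C(\delta+|v|)|v|+C\delta^2|U|$ pointwise. Therefore
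\begin{equation}\label{G}
\|G-Ww\|_a\le C\rho^2 .
\end{equation}

We next freeze the modulation parameters. Let $t_0\le t\le\min(t_0+L,t_*)$, and let $(\tau_0,c^\circ)$ be within $O(T)$ of $(\tau(t_0),c(t_0))$. A superscript $\circ$ denotes evaluation at the speed $c^\circ$ and the position $\tau^\circ=\tau_0+c^\circ(t-t_0)$. By Lemma \ref{lem:mod},
\[
|\tau-\tau^\circ|+|c-c^\circ|\le CL\rho\ll1,
\]
so the norms centered at $\tau$ and $\tau^\circ$ are equivalent.

\begin{lemma}\label{lem:freeze}
In the norm $\|\cdot\|_a$,
\[
v(t)=-\la\psi_1^\circ,w(t)\ra\zeta^\circ+\int_{t_0}^t\Phi^\circ(t,t')Q^\circ JW^\circ w(t')\,dt'+O\big(e^{-\mu(t-t_0)}\|v(t_0)\|_a+L\rho^2\big).
\]
Consequently $\|v\|_a\le C\delta$ on $[0,t_*]$.
\end{lemma}

\begin{proof}
By \eqref{veq}, \eqref{G} and Lemma \ref{lem:mod},
\[
\dot v=JA^\circ v+JW^\circ w-(\dot\tau-c)\xi_1^\circ-\dot c\,\xi_2^\circ+O(L\rho^2).
\]
Apply $Q^\circ$, which removes the terms $\xi_i^\circ$, and use Duhamel's formula with Lemma \ref{lem:decay}. This determines $Q^\circ v$. The constraints give $\la\psi_1^\circ,v\ra=-\la\psi_1^\circ,w\ra+O(L\rho^2)$ and $\la\psi_2^\circ,v\ra=O(L\rho^2)$, which determine $(1-Q^\circ)v$.

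For the last claim take $t_0=\max(0,t-L)$. The two main terms are $O(\delta)$. So are $L\rho^2$, $\|v(0)\|_a$ and $e^{-\mu L}\rho$.
\end{proof}

\begin{prop}\label{prop:avg}
If $t_0\in L\Z$ and $[t_0,t_0+L]\subset[0,t_*]$, then
\[
E(c(t_0+L))-E(c(t_0))=-TL\,\big(\Gamma(c(t_0))+O(T^{1/8-6\eta})\big).
\]
\end{prop}

\begin{proof}
Choose $(\tau_0,c^\circ)$ on the grid of Proposition \ref{prop:good}(c), and let $X$ be as there. Let $\tilde w(t)=e^{(t-t_0)J}X$. Let $\tilde v$ and $\tilde z$ be its response \eqref{resp} along the path $\tau^\circ$.

The difference $d=w-\tilde w$ solves $\dot d=Jd+J\mathcal N_0(w)$, and $d(t_0)=O(T)$ pointwise. In the norm $|\cdot|_{1/L,\tau_0}$ the free group is bounded for times up to $L$, by \eqref{free}, and $\mathcal N_0(w)$ has size $O(L^{1/2}\delta^2)$. Therefore
\[
|w-\tilde w|_{a,\tau^\circ}\le C|d|_{1/L,\tau_0}\le CL^{3/2}\delta^2\qquad\text{on }[t_0,t_0+L].
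\]
For $t'<t_0$, \eqref{free} with a small weight gives $|\tilde w(t')|_a\le C\delta e^{\mu(t_0-t')/2}$. So these times contribute $O(\delta e^{-\mu(t-t_0)})$ to $\tilde v(t)$. Comparing \eqref{resp} with Lemma \ref{lem:freeze}, we find
\[
|z-\tilde z|_a\le C\rho e^{-\mu(t-t_0)}+CL^{3/2}\rho^2 .
\]
The right side is $O(\rho)$. Freezing the coefficients in \eqref{qdef} costs $O(L\rho^3)$. Thus Lemma \ref{lem:mod} gives
\[
\Big|\frac d{dt}E(c)-q^\circ(t-t_0;X)\Big|\le C\rho^2e^{-\mu(t-t_0)}+CL^{3/2}\rho^3 .
\]
Integrate and use Proposition \ref{prop:good}(c). The increment of $E$ is
\[
-T\Gamma(c^\circ)L+O\big(\delta^2L^{1/2}+\rho^2+L^{5/2}\rho^3\big).
\]
With $L=T^{-1/4}$ the error is $O(TL\cdot T^{1/8-6\eta})$. Finally $\Gamma(c^\circ)=\Gamma(c(t_0))+O(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
Over a time $L$ the speed changes by $O(L\rho^2)$. Summing Proposition \ref{prop:avg} therefore gives
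\[
E(c(t))=E_0-T\int_0^t\Gamma(c(t'))\,dt'+O(T^{1/8-6\eta}),\qquad t\le t_* .
\]
Since $\Gamma$ is Lipschitz and $E'>0$, Gronwall's inequality yields $|c(t)-\bar c(Tt)|\le CT^{1/8-6\eta}$. Together with $\|v\|_a\le C\delta$, this shows that both inequalities in \eqref{boot} are strict at $t_*$. Hence $t_*=t_1$. By Lemma \ref{lem:virial}, $|z_n|\le C\rho T^{-b}$ for $|n-\tau|\le|\log T|$, and by Lemma \ref{lem:mod}, $|\dot\tau-c|\le C\rho$. Since $\eta$ can be taken arbitrarily small and $b\le\eta$, this proves \eqref{track} and the theorem.
\end{proof}

\appendix
\section{The Friction Coefficient in the Small $\eps$ Regime}

We prove Theorem \ref{thm:gamma}(iii), with $V_3=1$ and $c^2=1+\eps^2/12$. The convergence in \eqref{kdv} holds in $H^s$ with weight $\cosh(X/2)$ for every $s$. For $s\le5$ see \cite{M2}. Larger $s$ follow by iterating the equation $r_c=m_0(D)(V'(r_c)-r_c)$, whose rescaled symbol is $O((1+|\Xi|^2)^{-1})$ on the lines $|\operatorname{Im}\Xi|=\frac12$.

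The function $|B|$ is even and has period $2\pi c$. So \eqref{golden} becomes
\begin{equation}\label{Gk}
\Gamma=\frac{c^2}{8\pi}\int_0^{k_{\max}}\frac{(k_+-k_-)^2|B|^2}{P_-'(k_-)}\,dk_+,\qquad P_+(k_{\max})=\pi c .
\end{equation}
In this range $0<k_-<\min(k_+,\pi)$ and $k_+<5$. Hence $P_-'(k_-)\ge1$, $k_-\le\lambda$, and $k_+-k_-\ge\Omega(k_+)/c\ge k_+/C$. We rescale by
\[
X=\eps x,\qquad K=k_+/\eps,\qquad\Lambda=24\lambda/\eps^3,\qquad W_\eps=\eps^{-2}W,\qquad m^\eps(\Xi)=\eps^2m_\lambda(\eps\Xi).
\]
For fixed $K$ we have $\Lambda\to K+K^3$ and $k_-/\lambda\to\frac12$. For $Y=f-e^{iKX}$, equation \eqref{LS} reads
\begin{equation}\label{Y}
(1-m^\eps(D)W_\eps)\,Y=m^\eps(D)W_\eps e^{iKX}.
\end{equation}
We solve it in $L^2_{1/4}$. By a shift of contour, the solution also solves \eqref{LS} for smaller weights.

\subsection{Uniform Bounds for the Resolvent}

We compare with the KdV equation in the manner of \cite{FP34}. Pego and Weinstein \cite{PW} proved the following about $\partial_X(1-\partial_X^2-12\varphi)$ on $L^2_{1/4}$: its only spectrum in the closed right half plane is an isolated eigenvalue $0$, of algebraic multiplicity two. Let $m^0=12\Xi/(\Xi+\Xi^3-\Lambda)$. Up to an invertible factor, $1-m^0(D)\varphi$ is this operator minus $i\Lambda$.

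\begin{lemma}\label{lem:res}
Fix a small $K_0>0$. For small $\eps$, the operator $1-m^\eps(D)W_\eps$ has a uniformly bounded inverse on $L^2_{1/4}$ for $K\in[K_0,k_{\max}/\eps]$ and for complex $K$ with $|K|=K_0$. It is invertible for $0<|K|\le K_0$. For fixed $K$ it converges in norm to $1-m^0(D)\varphi$.
\end{lemma}

\begin{proof}
Let $\nu=s+i\eps/4$ and $|\operatorname{Im}\Lambda|\le\frac18$. Then
\[
\operatorname{Im}(P_\pm(\nu)-\lambda)\ge C^{-1}\eps\big(\eps^2+1\mp\cos(s/2)\big),\qquad|\Omega(\nu)|\le C(\eps+|\sin(s/2)|).
\]
So $|m^\eps|\le C\eps/(\eps+|\sin(s/2)|)$. This is uniformly bounded, and it is $O(1/R)$ unless $|s-2\pi j|\le R\eps$ for some integer $j$.

In that case put $\nu'=\nu-2\pi j$. One of the two fractions in \eqref{LS} contributes $O(R\eps^2)$ to $m^\eps$. The other contributes
\[
\frac{\eps^2\,\Omega(\nu')}{2\,(2\pi cj-\lambda+P_+(\nu'))},\qquad\text{where }P_+(\nu')=O(R^3\eps^3).
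\]
For $|\lambda|\le\pi c$ and $j\ne0$ this is $O(R\eps^3)$. For $j=0$ it converges to $m^0$ when $\Lambda$ is bounded, and it is $O(R/|\Lambda|)$ when $|\Lambda|\gg R^3$. Hence $m^\eps\to m^0$ uniformly on the line for bounded $\Lambda$, and $\sup|m^\eps|$ is small for large $\Lambda$ and small $\eps$. Large $\Lambda$ are now covered by a Neumann series. The remaining real $K\ge K_0$ and the circle $|K|=K_0$ are covered by \cite{PW} and norm convergence.

On the disc $|K|\le K_0$, the operator $m^\eps(D)W_\eps$ is compact and holomorphic in $K$. By the operator form of Rouch\'e's theorem \cite{GS}, the points at which $1-m^\eps(D)W_\eps$ is not invertible have total multiplicity two, as in the limit. Differentiating $c^2r_c''=\Delta_1V'(r_c)$ in $x$ and $c$ gives $\mathcal L_\lambda(r_c'-i\lambda\partial_cr_c)=O(\lambda^2)$. So $K=0$ already has multiplicity two, and there is no other such point.
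\end{proof}

\subsection{A Cancellation in the Reflection Amplitude}

From its definition $B$ appears to be of order $\eps$. The following identity shows that it is of order $\eps^3$. Let $\Psi(x)=\int_{-\infty}^xV'(r_c)$, which lies in $L^2_{-a}$.

\begin{lemma}\label{lem:id}
In the unscaled variable $x$,
\begin{equation}\label{Bid}
B=\int(W-V'(r_c))f+\int W(e^{-ik_-x}-1)f-\frac{i\lambda}{2c}\Big(\int Y\Psi+\frac i{k_+}\int\Psi'e^{ik_+x}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The profile equation gives $\Delta_1\Psi=c^2r_c'$, and also $\Psi''=(1+W)r_c'$. So the transpose of $\mathcal L_\lambda$ maps $\Psi$ to $2i\lambda c\Psi'-\lambda^2\Psi$. Pair this with $Y$ and use $\mathcal L_\lambda Y=\Delta_1(We^{ik_+x})$:
\begin{align*}
\int Y(2i\lambda c\Psi'-\lambda^2\Psi)&=c^2\int Wr_c'e^{ik_+x}=\int(c^2\Psi''-\Delta_1\Psi)e^{ik_+x}\\
&=(\omega_+^2-c^2k_+^2)\,\frac i{k_+}\int\Psi'e^{ik_+x}.
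\end{align*}
Since $\omega_+^2-c^2k_+^2=\lambda^2-2ck_+\lambda$, this says that the last term of \eqref{Bid} equals $\int V'(r_c)f$.
\end{proof}

\begin{lemma}\label{lem:dom}
For small $\eps$ and $0<K\le k_{\max}/\eps$ we have $K|B|\le C\eps^3/(1+K)$.
\end{lemma}

\begin{proof}
Note that $W-V'(r_c)=\frac12(V_4-1)r_c^2+O(r_c^3)$. Let $K\ge K_0$. Then $\tilde Y=e^{-iKX}Y$ solves $\tilde Y=m^\eps(D+K)W_\eps(1+\tilde Y)$. Differentiating this equation repeatedly and using Lemma \ref{lem:res} bounds five derivatives of $\tilde Y$ in $L^2_{1/4}$, uniformly in $K$ and $\eps$. Write
\[
e^{-ik_-x}-1=-ik_-x\int_0^1e^{-i\theta k_-x}d\theta .
\]
After rescaling, each term of \eqref{Bid} is a factor $O(\eps^3+\lambda)=O(\eps^3K^3)$ times Fourier integrals of functions bounded in $W^{5,1}$. Their frequencies are at least $K/C$. Hence $|B|\le C\eps^3K^{-2}$.

By Lemma \ref{lem:res}, $B$ is meromorphic on $|K|\le K_0$ with its only possible pole at $0$. The integrand of \eqref{golden} is bounded, so $KB$ is bounded for real $K$ near $0$ and is therefore holomorphic in the disc. On $|K|=K_0$, formula \eqref{Bid} and Lemma \ref{lem:res} give $|B|\le C\eps^3$. The maximum principle completes the proof.
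\end{proof}

\subsection{The Limit}

Fix $K>0$. Let $\mathsf t=\tanh(X/2)$, so that $\mathsf t'=2\varphi$, $\varphi'=-\mathsf t\varphi$ and $\mathsf t^2=1-4\varphi$. Put $\mathcal H=1-\partial_X^2-12\varphi$. Direct substitution shows that the KdV squared eigenfunction
\[
F=\frac{e^{iKX}(K+i\mathsf t)^2}{iK(K+i)^2}\qquad\text{satisfies}\qquad\mathcal HF'=i(K+K^3)F .
\]
Hence $F'-e^{iKX}$ solves the limit of \eqref{Y}, and $Y$ converges to it in $L^2_{1/4}$ by Lemma \ref{lem:res}. Pass to the limit in \eqref{Bid} and integrate by parts in the last two terms:
\[
\eps^{-3}B\to\frac{V_4-1}2\int\varphi^2F'+\frac{i(K+K^3)}{48}\int F\,(2\varphi+X\varphi').
\]
The last integral vanishes. Indeed, $\mathcal H\varphi'=0$ gives $\int F\varphi'=0$. Then $\mathcal H(2\varphi+X\varphi')=-2\varphi$ gives
\[
i(K+K^3)\int F\,(2\varphi+X\varphi')=-2\int F'\varphi=0 .
\]

Let $I_m=\int\varphi^me^{iKX}dX$. Then $I_1=\pi K/\sinh\pi K$. The identity $(\varphi^m)''=m^2\varphi^m-(4m^2+2m)\varphi^{m+1}$ gives $I_2=\frac16(1+K^2)I_1$ and $I_3=\frac1{20}(4+K^2)I_2$. Thus
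\[
\int\varphi^2F'=2\int\mathsf t\varphi^2F=\frac{2}{(K+i)^2}\Big(\frac{K^2+3}2I_2-\frac{20}3I_3\Big)=\frac{K-i}{K+i}\,\frac{I_2}3,
\]
and so
\[
\eps^{-3}|B|\to\frac{|V_4-1|}{36}\,\frac{\pi K(1+K^2)}{\sinh\pi K}.
\]
Lemma \ref{lem:dom} allows us to pass to the limit in \eqref{Gk}, where $P_-'(k_-)\to2$. For $j=2,3,4$, the integral $\pi\int_0^\infty K^{2j}\sinh^{-2}(\pi K)\,dK$ equals $\frac1{30},\frac1{42},\frac1{30}$. Therefore
\[
\eps^{-9}\Gamma\to\frac{(V_4-1)^2}{16\pi\cdot36^2}\int_0^\infty\frac{\pi^2K^4(1+K^2)^2}{\sinh^2\pi K}\,dK=\frac{(V_4-1)^2}{16\pi\cdot36^2}\cdot\frac{4\pi}{35}=\frac{(V_4-1)^2}{216\cdot840}.
\]
Since $\eps^9=216E^3(1+o(1))$, we obtain $\Gamma/E^3\to(V_4-1)^2/840$. Undoing the normalization $V_3=1$ proves Theorem \ref{thm:gamma}(iii). \qed

\end{document}
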